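\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\F}{{\bf F}}
\newcommand{\K}{{\bf K}}
\newcommand{\mass}{{\bf M}}
\newcommand{\FV}{{\rm FV}}
\newcommand{\modp}{{\rm mod}(p)}
\newcommand{\Pol}{{\rm Pol}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Integral lifts of $\Z_p$ cycles]{Integral lifts of cycles with coefficients in $\Z_p$ in spaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper studies how much mass is needed to replace a cycle with coefficients in $\Z_p$ by an integral cycle. We fix $p$ and the dimension $k\geq3$ of the cycle, and let the dimension $N$ of the ambient Euclidean space grow. We show that the necessary loss grows faster than every power of $\log N$.

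We use the notation of Ambrosio and Wenger \cite{AW}. Thus $\mathcal I_k$, ${\bf I}_k$ and $\mathscr F_k$ are the groups of integer rectifiable currents of finite mass, of integral currents and of flat chains, and $\mass_p\leq\mass$ is the mass $\modp$. For an integral cycle $\Gamma$ in $\R^N$ we set
$$\FV(\Gamma):=\inf\{\mass(Q):\ Q\ \text{integral},\ \partial Q=\Gamma\}.$$

It is proved in \cite{AW}, in compact convex subsets of suitable Banach spaces, that a flat chain of finite $\mass_p$ mass has an integer rectifiable representative. For a one-dimensional cycle $\modp$ the representative can be chosen to be a cycle \cite[Theorem~4.1]{AW}, and the dimension of the space plays no role in the proof; see also \cite{MS}. For $k>1$ the problem goes back to Federer \cite[4.2.26]{F}, and in $\R^N$ it was solved by R.~Young \cite{Y}: every $k$-cycle $T$ $\modp$ of finite mass is congruent to an integral cycle $Z$ with
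\begin{equation}\label{young}
\mass(Z)\leq C(k,p,N)\,\mass_p(T).
\end{equation}
As a consequence $\FV(\Gamma)\leq C\,\FV(p\Gamma)$. Recently Gennaioli, Marinucci, Rindler and Turnbull \cite{GMRT} removed the dependence on $p$, so that integral and real filling masses are comparable. Both results leave open the dependence on $N$, which decides whether they extend to the setting of \cite{AW}. The examples of L.~C.~Young, Morgan and White \cite{LCY,Mo,Wh} show that $\FV(p\Gamma)<p\,\FV(\Gamma)$ can occur. We know of no published example forcing the constants to grow with $N$.

Our main result is the following.

\begin{theorem}[Cost of dividing by $p$]\label{tmain}
For every $p\geq2$ there exist $c>0$ and $N_0$ with the following property. If $k\geq3$ and $N\geq k+N_0$, there are a polyhedral chain $T\in{\bf I}_k(\R^N)$ and a nonzero integral cycle $\Gamma$ with $\partial T=p\Gamma$ and
$$\FV(\Gamma)\geq\exp\bigl((\log(N-k))^c\bigr)\,\mass(T).$$
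\end{theorem}

For instance, there are two-dimensional cycles in $\R^N$ whose least filling volume is $\exp((\log N)^c)$ times that of their double. Since $T/p$ is a real filling of $\Gamma$, the same lower bound holds for the constant of \cite{GMRT}. For \eqref{young} we obtain:

\begin{corollary}[Cost of lifting]\label{clift}
The chain $T$ is a cycle $\modp$, and every integral cycle $Z$ with $Z=T$ $\modp$ satisfies $\mass(Z)\geq\exp\bigl((\log(N-k))^c\bigr)\mass_p(T)$.
\end{corollary}

In particular Theorem~4.1 of \cite{AW} does not extend to $k=3$. Also, in contrast with the Euclidean case \cite{Y}, the multiples of $p$ are not closed among flat chains.

\begin{corollary}[Hilbert space]\label{chilb}
For every $p\geq2$ there are a compact convex set $E\subset\ell^2$ and $T\in\mathcal I_3(E)$, with $\partial T=0$ $\modp$, such that $T$ is congruent $\modp$ to no cycle in ${\bf I}_3(E)$ and $\partial T\notin p\,\mathscr F_2(E)$.
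\end{corollary}

We do not obtain a power of $N$ in Theorem~\ref{tmain}, and we do not know the true order of growth. The method gives no information for $k=2$.

The chain $T$ lives on a closed, negatively curved $3$-complex whose vertex links have $p$-torsion. Because of this torsion, every cycle homologous to $\Gamma$ in the complex must visit every vertex; links of this kind were used by Avramidi, Okun and Schreve \cite{AOS}, and for filling functions by Li and Manin \cite{LM}. The difficulty is to place such a complex in a Euclidean space of moderate dimension, so that a thick neighbourhood of it keeps this topology. This is the content of the next theorem, where $d_X$ is the distance in the Schreier graph.

\begin{theorem}[Euclidean models of Coxeter groups]\label{tcox}
Let $W$ be a right-angled Coxeter group with $m\geq1$ generators. For every sufficiently large power of two $R$ there are a finite transitive right $W$-set $X$ and a map $f:X\to\R^N$, with $N\leq\exp((\log R)^{m+3})$, such that:
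\begin{itemize}
\item[(a)] $xg\neq x$ for all $x\in X$, if $0<|g|\leq R^2$ or if $|g|$ is odd;
\item[(b)] $\min\{d_X(x,x'),R\}\leq|f(x)-f(x')|^2\leq32m\min\{d_X(x,x'),R\}$ for all $x,x'\in X$.
\end{itemize}
\end{theorem}

The proof of Theorem~\ref{tcox} builds on several earlier ideas. For free groups, finite quotients with good Hilbert embeddings were obtained from homology covers by Arzhantseva, Guentner and \v Spakula \cite{AGS}. Shrinking a hypercube by a Reed--Muller code is the idea of the ``short code'' \cite{Short}; see also \cite{GVZ}. The way we detect a distant wall is modelled on the walls in wreath products of Cornulier, Stalder and Valette \cite{CSV}, and controlling all parabolic cosets by induction is in the spirit of Otto \cite{O}.

The paper is organized as follows. Section~\ref{s2} collects the tools. Section~\ref{s3} contains the main induction, which adds the generators of $W$ one at a time, and in Section~\ref{s4} a last covering completes the proof of Theorem~\ref{tcox}. In Section~\ref{s5} we show that a $2$-cycle near $f(X)$ can be replaced by a simplicial cycle with a number of triangles proportional to its area. The constant must not depend on $N$ or $R$, so the deformation theorem of $\R^N$ cannot be used. Theorem~\ref{tmain} and its corollaries are proved in Section~\ref{s6}.

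\section{Notation and basic results}\label{s2}

Throughout, $R$ is a sufficiently large power of two, and $C$ denotes constants depending only on the Coxeter group under consideration.

\subsection{Currents}
If $T,Z\in\mathcal I_k(\R^N)$ have compact support and are congruent $\modp$, then $T-Z=pQ$ with $Q\in\mathcal I_k(\R^N)$ \cite[4.2.26]{F}. So, if $\partial T=p\Gamma$ and $\partial Z=0$, then $\partial Q=\Gamma$ and
\begin{equation}\label{lift}
\mass(Z)\geq p\,\FV(\Gamma)-\mass(T).
\end{equation}
For $T$ with compact support, \eqref{lift} extends to all integral cycles $Z=T$ $\modp$ by projecting on a large ball. When $\Gamma$ is polyhedral, $\FV(\Gamma)$ can be computed with polyhedral chains (Lemma~\ref{lpoly}).

\subsection{Right-angled Coxeter groups}
The group $W$ is generated by a set $S$ of $m$ involutions, the only other relations being that certain pairs commute. We write $|g|$ for the word length, $|g|_s$ for the number of letters $s$ in a reduced word for $g$, $W_A$ for the subgroup generated by $A\subset S$, and ${\rm lk}(s)$ for the set of generators different from $s$ that commute with $s$. We use two standard facts \cite{D}.

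First, every $g\in W_AW_B$ can be written as $ab$, with $a\in W_A$, $b\in W_B$ and $|a|+|b|=|g|$.

Second, for $A={\rm lk}(s)\cup\{s\}$ and $B=S\setminus\{s\}$, the group $W$ is the amalgam of $W_A$ and $W_B$ over $W_{{\rm lk}(s)}=W_A\cap W_B$. Let $\mathcal T_s$ be its Bass--Serre tree, whose edges $gW_{{\rm lk}(s)}$ join $gW_A$ to $gW_B$. The geodesic from $W_B$ to $gW_B$ has $2|g|_s$ edges, namely the cosets of the prefixes of a reduced word for $g$ that end just before or just after a letter $s$.

\subsection{Polynomials over $\F_2$}
Let $H$ be a finite $\F_2$-vector space and let $\Pol_d(H)$ be the space of functions $H\to\F_2$ of degree at most $d$. For $E\subset H$ we set $\ev_E(\phi):=\sum_{e\in E}\phi(e)$, and we denote by $\cl_d(E)$ the set of common zeros of all elements of $\Pol_d(H)$ that vanish on $E$. We shall often use \emph{interpolation}: if $\#E<2^{t+1}$, every function on $E$ is the restriction of an element of $\Pol_t(H)$. This is the formula for the minimum distance of Reed--Muller codes.

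Assume $2^d\geq R^2$ and $\dim H\geq d+2$. A \emph{$d$-test} is a family of $2^d/R$ independent, uniformly distributed affine subspaces $F\subset H$ of codimension $d$. A given point lies in one of them with probability at most $1/R$. A functional $\xi\in\Pol_d(H)^*$ \emph{passes} the test if $\xi(1_F)=0$ for all these $F$. The next lemma is deduced in the Appendix from \cite{BKSSZ}.

\begin{lemma}\label{ltest}
{\rm(i)} If, with probability $>1/2$, all members of a family $(\xi_a)$ pass a $d$-test, then $\xi_a=\ev_{E_a}$ for sets $E_a$ whose union has at most $4R$ points.

{\rm(ii)} If $\#E<2^d$, then $\ev_E$ fails a $d$-test with probability at least $\frac14\min\{\#E/R,1\}$.
\end{lemma}

\section{Separation of parabolic cosets}\label{s3}

Write $S=\{s_1,\dots,s_m\}$, $S_j=\{s_1,\dots,s_j\}$ and $W_j=W_{S_j}$, and set
$$L_j:=(7R)^j,\qquad\Lambda:=L_{m+1}.$$
For a partition $\cP$, we denote by $\cP(x)$ the cell of $x$. In the next statement $\lambda_A(x)$ should be thought of as a name for the coset $xW_A$, and $\mu_{A,B}$ as a test of whether two cosets meet. Property (iv) says that the cell of $x$ usually avoids a distant coset, and that a polynomial of bounded degree witnesses this. It is stated for all vectors $\lambda$, not only for names of cosets, because the induction needs this.

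\begin{proposition}\label{pind}
For $0\leq j\leq m$ there is an integer $D\geq2$, independent of $R$, for which the following objects exist: a finite right $W_j$-set $X$; an integer $n\geq\Lambda$ with $\log n\leq D(\log R)^{j+1}$; maps $\lambda_A:X\to\F_2^n$ and polynomial maps $\mu_{A,B}:\F_2^n\times\F_2^n\to\F_2^n$ of degree at most $D$, for $A,B\subset S_j$; and a random partition $\cP$ of $X$. For all $x\in X$ and $s\in S_j$ they satisfy:
\begin{itemize}
\item[(i)] $\lambda_A$ is $W_A$-invariant, $\lambda_\emptyset$ is injective, and there is $\sigma:X\to\{\pm1\}$ with $\sigma(xs)=-\sigma(x)$;
\item[(ii)] $\mu_{A,B}(\lambda_A(x),\lambda_B(xg))$ vanishes if $g\in W_AW_B$, and does not vanish if $g\in W_j\setminus W_AW_B$ and $|g|\leq\Lambda$;
\item[(iii)] $\cP(x)\neq\cP(xs)$ with probability at most $2/R$;
\item[(iv)] if $\lambda\in\F_2^n$ belongs to $\cl_D\,\lambda_A(\cP(x))$ with probability $>1/2$, then $\lambda=\lambda_A(xg)$ for some $g\in W_j$ with $|g|\leq L_j$.
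\end{itemize}
\end{proposition}

Notice that (ii) implies
\begin{equation}\label{inj}
\lambda_A(x)=\lambda_A(xg),\quad|g|\leq\Lambda\qquad\Longrightarrow\qquad g\in W_A.
\end{equation}

\noindent{\sc Proof.} For $j=0$ we take a point, $n=\Lambda$, and all $\lambda_A$, $\mu_{A,B}$ equal to zero. Assume that the objects are given for $j-1$; those for $j$ will carry a prime. Put $s=s_j$ and $J={\rm lk}(s)\cap S_{j-1}$, and write $A_0=A\setminus\{s\}$ for $A\subset S_j$.

\medskip\noindent{\bf Step 1.} (A group of transvections.) Identify $\F_2^n$ with the additive group of the field $\K$ with $2^n$ elements, and let $\mathcal M$ be the set of monomials of degree at most $D$ on $\F_2^n$. On $V=\K^2\oplus\K^{\mathcal M}\oplus\K^{\mathcal M}$ consider the alternating form
$$\langle(a,b,w_1,w_2),(a',b',w_1',w_2')\rangle=ab'+a'b+w_1\cdot w_2'+w_1'\cdot w_2.$$
For $A\subset S_j$ write $\mu_{A_0,J}(r,\omega)=\sum_Mc_M(r)M(\omega)$, and set, for $r,\omega\in\F_2^n$,
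$$v_\omega:=(1,\omega,(M(\omega))_M,0),\qquad e_A(r):=(0,0,0,(c_M(r))_M).$$
Then
$$\langle v_\omega,v_{\omega'}\rangle=\omega+\omega',\qquad\langle e_A(r),v_\omega\rangle=\mu_{A_0,J}(r,\omega),\qquad\langle e_A(r),e_B(r')\rangle=0.$$
Let $\hat V=V\otimes_\K\K[y]/(y^{\Lambda+1})$ and $\mathcal E={\rm End}(\hat V)\times\F_2$. We multiply elements of $\mathcal E$ by composing the first components and adding the second ones, and we let them act on $\hat V$ through the first component. The group $G={\rm Sp}(\hat V)\times\F_2$ is cut out in $\mathcal E$ by quadratic equations over $\F_2$. Let $\tau_\omega\in G$ have second component $1$ and first component
$$w\mapsto w+y\langle w,v_\omega\rangle v_\omega.$$
It is an involution. For $w\in V$ and $1\leq\ell\leq\Lambda$, the coefficient of $y^\ell$ in $\tau_{\omega_1}\cdots\tau_{\omega_\ell}w$ is
$$\langle w,v_{\omega_\ell}\rangle\prod_{i<\ell}(\omega_i+\omega_{i+1})\,v_{\omega_1}.$$
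Hence, if $\omega_i\neq\omega_{i+1}$ for all $i$ and $\Pi=\tau_{\omega_1}\cdots\tau_{\omega_\ell}$, then $\Pi\neq1$. Moreover, if $e,e'\in V$ satisfy $\langle e,v_{\omega_1}\rangle\neq0$ and $\langle e',v_{\omega_\ell}\rangle\neq0$, then
\begin{equation}\label{free}
\Pi e\neq e,\qquad\Pi e'\neq e',\qquad\langle e,\Pi e'\rangle\neq0.
\end{equation}
The first inequality uses only the assumption on $e$ (consider $\Pi^{-1}$), and the second only the assumption on $e'$.

\medskip\noindent{\bf Step 2.} (The set $X'$ and the maps $\lambda'_A$.) Let $H=\mathcal E\times\F_2^n$ and $\iota(\alpha,\omega)=(\alpha\tau_\omega,\omega)$. The map $\iota$ is an involution of $H$ without fixed points, of degree at most $2D+1$. Set
$$t:=\log_2R+3,\qquad d:=(2D+1)(t+D),\qquad X':=X\times G\times\Pol_{d+D}(H)^*.$$
The group $W_{j-1}$ acts on the first factor, and
$$(x,\kappa,z)s:=\bigl(x,\ \kappa\tau_\omega,\ z+\ev_{\{(\kappa,\omega),\,\iota(\kappa,\omega)\}}\bigr),\qquad\omega=\lambda_J(x).$$
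This is an involution commuting with $W_J$, so that $W_j$ acts on $X'$. We call $(\kappa,\omega)$ and $\iota(\kappa,\omega)$ the two \emph{halves} of this edge of the Schreier graph. The sign $\sigma'$ is $\sigma(x)$ times the sign given by the second component of $\kappa$.

Fix $A\subset S_j$. To a pair $(r,q)$, with $r\in\F_2^n$, we attach an affine map $\Theta$ on $\mathcal E$ and a list of polynomials $O_a\in\Pol_D(H)$ in the variable $(\alpha,\omega)$.
\begin{itemize}
\item If $s\notin A$, then $q\in\mathcal E$ and $\Theta(\alpha)=\alpha+q$. The list consists of the $\F_2$-coordinates of $\Theta(\alpha)$ and of all monomials of degree at most $D$, including $1$.
\item If $s\in A$, then $q\in\hat V$ and $\Theta(\alpha)=\alpha e_A(r)+q$. The list consists of the $\F_2$-coordinates of $\Theta(\alpha)$ and of $\mu_{A_0,J}(r,\omega)$.
\end{itemize}
The coefficients of the $O_a$ are polynomials of degree at most $D$ in $(r,q)$. Let $I\subset H$ be the set of common zeros of the $O_a$. It is empty in the first case. It is $\iota$-invariant in the second, because $\tau_\omega$ fixes $e_A(r)$ when $\mu_{A_0,J}(r,\omega)=0$.

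For $u=(x,\kappa,z)$ put $r=\lambda_{A_0}(x)$, and put $q=\kappa$ or $q=\kappa e_A(r)$ respectively, so that $\Theta(\kappa)=0$. Define
$$\lambda'_A(u):=\bigl(r,q,(\zeta_a)_a\bigr),\qquad\zeta_a(\phi):=z(O_a\phi)\quad\text{for }\phi\in\Pol_d(H).$$
This map is clearly $W_{A_0}$-invariant. If $s\in A$, both halves of the $s$-edge at $u$ lie in $I$ by (ii), so that $\lambda'_A(us)=\lambda'_A(u)$. The map $\lambda'_\emptyset$ is injective because the products $O_a\phi$ span $\Pol_{d+D}(H)$. This proves (i).

We have $\dim H\leq(n\Lambda)^C$. So, after padding with zeros, all the $\lambda'_A$, and the maps $\mu'_{A,B}$ below, take values in $\F_2^{n'}$ with $\Lambda\leq n'\leq(n\Lambda)^{Cd}$. Hence $\log n'\leq C(\log R)^{j+1}$. We choose $D'\geq2D$ not smaller than this last constant.

\medskip\noindent{\bf Step 3.} (Proof of (ii).) The value of $\mu'_{A,B}$ at $(r,q,\zeta)$, $(r',q',\zeta')$ has two components. The first is $\mu_{A_0,B_0}(r,r')$. The second is
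$$q+q',\qquad q+q'e_A(r),\qquad qe_B(r')+q',\qquad\langle q,q'\rangle,$$
according as $s$ belongs to neither of $A,B$, to $A$ only, to $B$ only, or to both. Both components vanish at $(\lambda'_A(u),\lambda'_B(u))$, and by invariance this gives the first half of (ii).

For the second half we may assume, again by invariance, that $g$ has minimal length in $W_AgW_B$. Take a reduced expression $g=h_0sh_1\cdots sh_\ell$ with $h_i\in W_{j-1}$. If $\ell=0$, the first component is nonzero by induction.

If $\ell\geq1$ and $u=(x,\kappa,z)$, the $G$-component of $ug$ is $\kappa\Pi$, where $\Pi=\tau_{\omega_1}\cdots\tau_{\omega_\ell}$ and $\omega_i=\lambda_J(xh_0\cdots h_{i-1})$. Since the expression is reduced, $h_i\notin W_J$ for $0<i<\ell$, so $\omega_i\neq\omega_{i+1}$ by \eqref{inj}. If $s\in A$, then $h_0\notin W_{A_0}W_J$. Indeed, if $h_0=ab$ with $a\in W_{A_0}$, $b\in W_J$ and $|b|\leq|h_0|$, then $sa^{-1}g=bh_1s\cdots sh_\ell$ would be shorter than $g$. By induction $\langle e_A(r),v_{\omega_1}\rangle\neq0$. In the same way $\langle e_B(r'),v_{\omega_\ell}\rangle\neq0$ if $s\in B$. In each of the four cases the second component is then nonzero, by $\Pi\neq1$ or by \eqref{free}.

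\medskip\noindent{\bf Step 4.} (The partition, and the equations of its cells.) Sample $\cP$ and a $d$-test in $H$. In the Schreier graph of $X'$, delete the edges labelled in $S_{j-1}$ whose projection to $X$ joins different cells of $\cP$, and delete the $s$-edges with a half in one of the subspaces $F$ of the test. Let $\cP'$ be the partition into connected components of what is left. Each edge is deleted with probability at most $2/R$, which proves (iii).

Fix $A$ and $u=(x,\kappa,z)$. Given any $\lambda=(r,q,\zeta)$, let $\Theta$, $O_a$, $I$ be attached to $(r,q)$, and set
$$\xi_a(\phi):=\zeta_a(\phi)+z(O_a\phi),\qquad\phi\in\Pol_d(H).$$
Suppose first that $\lambda=\lambda'_A(u')$ with $u'=(x',\kappa',z')\in\cP'(u)$. Join $u$ to $u'$ by a path of undeleted edges, and let $Y\subset H$ be the sum modulo $2$ of the halves of its $s$-edges. Then $\xi_a(\phi)=\ev_Y(O_a\phi)$. The set $Y$ is $\iota$-invariant, is contained in $G\times\lambda_J(\cP(x))$, and misses all the $F$. Moreover $\ev_Y(\psi)=\psi(\kappa)+\psi(\kappa')$ for every function $\psi$ of $\alpha$ alone, and $\Theta(\kappa')=0$. Therefore, for all $\phi\in\Pol_t(H)$ and $\psi\in\Pol_t(\mathcal E)$,
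\begin{align}
&\xi_a(O_b\phi)=\xi_b(O_a\phi),\qquad\xi_a(O_a\phi)=\xi_a(\phi),\label{e1}\\
&\xi_a((O_b\circ\iota)\phi)=\xi_b((O_a\phi)\circ\iota),\label{e2}\\
&\xi_a(\psi)=O_a(\kappa)\psi(\kappa)\quad\text{if $O_a$ is a coordinate of $\Theta$},\label{e3}\\
&\xi_a(\pi\phi)=0\quad\text{if $\pi\in\Pol_D(H)$ vanishes on $G\times\lambda_J(\cP(x))$},\label{e4}\\
&\xi_a(1_F)=0\quad\text{for all $F$ in the test},\qquad r\in\cl_D\,\lambda_{A_0}(\cP(x)).\label{e5}
\end{align}
By the choice of $d$, all arguments of the $\xi_a$ have degree at most $d$. Each of these conditions is a system of polynomial equations of degree at most $2D$ in $\lambda$. Hence they hold at every point of $\cl_{D'}\lambda'_A(\cP'(u))$. The padding coordinates vanish there too.

\medskip\noindent{\bf Step 5.} (Proof of (iv).) Assume that $\lambda$ lies in this closure with probability $>1/2$. Then \eqref{e1}--\eqref{e3} hold, and \eqref{e4}, \eqref{e5} hold with probability $>1/2$. By induction, $r=\lambda_{A_0}(xg_0)$ with $|g_0|\leq L_{j-1}$. By Lemma~\ref{ltest}, $\xi_a=\ev_{E_a}$, where $E:=\bigcup_aE_a$ has at most $4R$ points. Since $2^{t+1}=16R$, we can interpolate on all the sets met below.

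From \eqref{e1} we get $1_{E_a}O_b=1_{E_b}O_a$ and $1_{E_a}O_a=1_{E_a}$. At a point of $E_a$ this gives $O_a=1$, and then $1_{E_b}=O_b$ for all $b$. Thus
$$E\cap I=\emptyset,\qquad\xi_b(\phi)=\ev_E(O_b\phi)\quad\text{for all }b.$$
Now \eqref{e2} gives $(1_E+1_E\circ\iota)\,O_a\,(O_b\circ\iota)=0$ for all $a,b$. Since $I$ is $\iota$-invariant and misses $E$, the set $E$ is $\iota$-invariant.

By \eqref{e4}, each $(\alpha,\omega)\in E$ lies in $\cl_D(G\times\lambda_J(\cP(x)))$ with probability $>1/2$. So $\alpha\in G$ and, by induction, $\omega=\lambda_J(xg_\omega)$ with $|g_\omega|\leq L_{j-1}$.

We regard $E$ as a graph with vertices in $G$ and at most $2R$ edges: the pair $(\alpha,\omega)$, $\iota(\alpha,\omega)$ is an edge with label $\omega$ joining $\alpha$ and $\alpha\tau_\omega$. Distinct edges at a vertex have distinct labels, so by Step~1 the graph is a forest.

No component of this forest contains two zeros of $\Theta$. This is obvious if $s\notin A$. If $s\in A$, the first edge of a path starting at a zero of $\Theta$ is not in $I$. Its label therefore satisfies $\langle e_A(r),v_{\omega_1}\rangle\neq0$, and by \eqref{free} the path cannot end at a zero of $\Theta$.

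Finally, \eqref{e3} says that an element $\alpha\in G$ with $\Theta(\alpha)\neq0$ has odd degree if and only if $\alpha=\kappa$. Looking at the leaves, we conclude that $E$ is a single path, possibly of length zero, from $\kappa$ to a zero $\kappa'$ of $\Theta$. Let $\omega_1,\dots,\omega_\ell$ be its labels, and set
$$g:=(g_{\omega_1}sg_{\omega_1}^{-1})\cdots(g_{\omega_\ell}sg_{\omega_\ell}^{-1})\,g_0.$$
Then $ug=(xg_0,\kappa',z+\ev_E)$, so that $\lambda'_A(ug)=\lambda$, and $|g|\leq2R(2L_{j-1}+1)+L_{j-1}\leq L_j$.\qed

\section{Euclidean models of Coxeter groups}\label{s4}

Property (iv) with $A=\emptyset$ separates points at distance larger than $L_m$, but it does not give the linear lower bound in Theorem~\ref{tcox}(b). We obtain that bound by passing to one more covering, which records the walls crossed by a path.

\medskip\noindent{\bf Proof of Theorem~\ref{tcox}.} Take the objects of Proposition~\ref{pind} for $j=m$, and put $L=L_m$. For $s\in S$ let $A={\rm lk}(s)\cup\{s\}$, $B=S\setminus\{s\}$ and
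$$\omega_s(x):=(\lambda_A(x),\lambda_B(x))\in H:=\F_2^{2n}.$$
This map is invariant under ${\rm lk}(s)$. Let $t=\log_2R+3$, and let $d$ be the least integer with $2^d>\Lambda$ and $d\geq t+D$. We let $W$ act on $\hat X:=X\times\prod_{s\in S}\Pol_d(H)^*$ as follows: $s$ sends $x$ to $xs$, adds to the component $z_s$ the evaluations at $\omega_s(x)$ and at $\omega_s(xs)$, and fixes the other components. The defining relations of $W$ are respected. Property (a) holds in $\hat X$ by (i) and \eqref{inj}.

Sample $\cP$ and a $d$-test in $H$. Delete the $s$-edge at $(x,z)$ if $\cP(x)\neq\cP(xs)$, or if $\omega_s(x)$ or $\omega_s(xs)$ lies in a subspace of the test. Let $\delta(u,u')$ be the probability that $u$ and $u'$ are not connected afterwards. Then
\begin{equation}\label{upper}
\delta(u,u')\leq\min\{4d_{\hat X}(u,u')/R,1\}.
\end{equation}

Fix $u=(x,z)$. Since $6L\leq\Lambda$, \eqref{inj} shows that the vertices and edges of $\mathcal T_s$ represented by elements $g$ of length at most $3L$ are labelled injectively by $\lambda_A(xg)$, $\lambda_B(xg)$ and $\omega_s(xg)$. For $|g|\leq L$ let $E_s(g)\subset H$ be the set of labels of the edges of the geodesic from $W_B$ to $gW_B$. It has $2|g|_s<2^d$ points, and the $s$-components of $u$ and $ug$ differ by $\ev_{E_s(g)}$. This difference passes the test whenever $u$ and $ug$ are connected. Choosing $s$ with $|g|_s\geq|g|/m$, Lemma~\ref{ltest}(ii) gives
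\begin{equation}\label{lower}
\delta(u,ug)\geq\frac1{4m}\min\{|g|/R,1\}\qquad\text{for }|g|\leq L.
\end{equation}

We claim that $\delta(u,u')<1/2$ implies $u'=ug$ with $|g|\leq L$. Write $u'=(x',z')$. By (iv) with the empty set of generators, $x'=xg$ with $|g|\leq L$. Fix $s$ and put $\xi=z_s+z'_s$. Whenever $u$ and $u'$ are connected, $\xi$ is a sum of evaluations at points of $\omega_s(\cP(x))$ outside the subspaces of the test. Hence $\xi=\ev_E$ with $\#E\leq4R$. Applying $\xi$ to products $\pi\phi$ as in \eqref{e4}, we see that $E\subset\cl_D\,\omega_s(\cP(x))$ with probability $>1/2$.

By (iv), each $e\in E$ is then of the form $(\lambda_A(xg_1),\lambda_B(xg_2))$ with $|g_i|\leq L$. Also $\mu_{A,B}(e)=0$, because $\mu_{A,B}$ vanishes on $\omega_s(X)$. By (ii), $g_1^{-1}g_2=ab$ with $a\in W_A$, $b\in W_B$ and $|a|\leq2L$, so that $e=\omega_s(xg_1a)$. Thus $E$ is the set of labels of a finite set of edges of $\mathcal T_s$.

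Summing along a path from $u$ to $u'$, we find that $\xi(\psi)=0$ for polynomials $\psi$ in the first coordinate, and $\xi(\psi)=\psi(\lambda_B(x))+\psi(\lambda_B(xg))$ for polynomials in the second. By interpolation, our set of edges has boundary $W_B+gW_B$ modulo $2$. In a tree this forces $E=E_s(g)$. As $s$ is arbitrary, $u'=ug$, and the claim is proved.

It follows that $\delta(u,u')\geq\frac1{4m}\min\{d_{\hat X}(u,u')/R,1\}$ for all $u,u'$. Now let $\Omega$ be the underlying probability space, and send $u$ to the element of $L^2(\Omega;\ell^2)$ given by $\sqrt{2mR}$ times the basis vector indexed by the component of $u$. Squared distances are $4mR\,\delta$, so they lie between $\min\{d_{\hat X},R\}$ and $16m\min\{d_{\hat X},R\}$.

We restrict to one orbit and apply the Johnson--Lindenstrauss lemma \cite{JL}: $M$ points of a Hilbert space can be mapped to $\R^N$, with $N\leq C\log M$, so that all squared distances are multiplied by factors in $[1,2]$. Since $\log_2\#\hat X\leq n+m(2n+1)^d$ and $d\leq C\log R$, we get $\log N\leq C(\log R)^{m+2}\leq(\log R)^{m+3}$.\qed

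\section{Simplicial approximation near $f(X)$}\label{s5}

From now on $X$ and $f$ are as in Theorem~\ref{tcox}. We set
$$\rho:=\sqrt R/50,\qquad U:=\{y\in\R^N:\ {\rm dist}(y,f(X))<\rho\}.$$
Let $\cR$ be the simplicial complex whose simplices are the subsets of $X$ of diameter at most $R$. Its points are probability vectors on $X$.

We map $U$ to $\cR$ by Gaussian weights, in the manner of the barycentre method \cite{BCG}. The plain Gaussian weights may have large derivatives. We correct them by a shift, which is Minty's parametrization of a monotone map.

\begin{lemma}\label{lsmooth}
There is a smooth map $P=(P_x)_{x\in X}:U\to\cR$ such that $P_x(y)=0$ unless $|y-f(x)|<20\rho$, and
\begin{equation}\label{fisher}
\sum_{x:\,P_x(y)>0}P_x(y)\,|\partial_v\log P_x(y)|^2\leq C|v|^2\qquad\forall y\in U,\ v\in\R^N.
\end{equation}
\end{lemma}

\noindent{\sc Proof.} Since $40\rho<\sqrt R$, the points $x$ with $|y-f(x)|<20\rho$ form a set of diameter less than $R$. Their number is at most $(m+1)^R=e^{\rho^2/\theta}$, where $\theta:=1/(2500\log(m+1))$.

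Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,10]$ and to $0$ on $[19,\infty)$, and put $\chi_x(y)=\chi(|y-f(x)|/\rho)$. For $\beta\in\R^N$ set
$$w_x(y,\beta):=\chi_x(y)^2e^{-|f(x)-y+\beta|^2/\theta},\qquad\Psi(y,\beta):=\theta\log\sum_xw_x(y,\beta)+2|\beta|^2.$$
The Hessian of $\Psi$ in $\beta$ is twice the identity plus a nonnegative multiple of a covariance matrix. So $\Psi(y,\cdot)$ has a unique minimizer $\beta(y)$, which is smooth in $y$. Let $P(y)$ be the normalization of $(w_x(y,\beta(y)))_x$. The equation for the minimizer is
\begin{equation}\label{bar}
\sum_xP_x(y)f(x)=y+\beta(y).
\end{equation}
We have $\Psi(y,0)\leq\rho^2$. Keeping only a nearest point of $f(X)$, we also have $\Psi(y,\beta)\geq2|\beta|^2-(\rho+|\beta|)^2$. Hence $|\beta(y)|\leq3\rho$, and $\sum_xw_x\geq e^{-16\rho^2/\theta}$ at the minimizer.

Let $|v|=1$. Where $P_x>0$, put $\ell_x=\partial_v\log P_x$ and $\varepsilon_x=2\partial_v\log\chi_x$. If $\varepsilon_x\neq0$ then $|f(x)-y+\beta|\geq7\rho$, so that
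$$\sum_xP_x\varepsilon_x^2\leq C\rho^{-2}e^{(1+16-49)\rho^2/\theta}\leq1.$$
Up to a term independent of $x$, we have $\ell_x=\varepsilon_x+\frac2\theta\langle v-\partial_v\beta,f(x)\rangle$. In addition $\sum P_x\ell_x=0$, and \eqref{bar} gives $\sum P_x\ell_xf(x)=v+\partial_v\beta$. Therefore $\mathcal J:=\sum P_x\ell_x^2$ satisfies
$$\mathcal J=\sum_xP_x\ell_x\varepsilon_x+\frac2\theta\langle v-\partial_v\beta,v+\partial_v\beta\rangle\leq\sqrt{\mathcal J}+\frac2\theta,$$
and \eqref{fisher} follows.\qed

\medskip
The next step uses the exponential clocks familiar from randomized rounding.

\begin{lemma}\label{lcount}
Let $Z$ be a piecewise smooth integral $2$-cycle in $U$. Then $P_\sharp Z$ is homologous in $\cR$ to a simplicial cycle with at most $C\mass(Z)$ triangles, counted with multiplicity.
\end{lemma}

\noindent{\sc Proof.} Let $(\eta_x)_{x\in X}$ be independent exponential variables of mean $1$. Call $y$ a \emph{triple point} of type $\{x_0,x_1,x_2\}$ if these three distinct indices all maximize $P_x(y)/\eta_x$. This means that, for some $\vartheta>0$,
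$$(\eta_{x_0},\eta_{x_1},\eta_{x_2})=\vartheta\,(P_{x_0},P_{x_1},P_{x_2})(y),\qquad\eta_x\geq\vartheta P_x(y)\quad\text{for all other }x.$$
Let $\Sigma$ be a smooth piece of $Z$. Apply Sard's theorem and the area formula to the map $(y,\vartheta)\mapsto\vartheta(P_{x_0},P_{x_1},P_{x_2})(y)$ on $\Sigma\times(0,\infty)$. Almost surely the triple points are regular and interior to $\Sigma$, and no fourth index attains the maximum. Since $\sum P_x=1$, the expected number of triple points of the given type is
$$\int_\Sigma\int_0^\infty\vartheta^2e^{-\vartheta}P_{x_0}P_{x_1}P_{x_2}\bigl|\det\bigl(1,\partial_1\log P_{x_i},\partial_2\log P_{x_i}\bigr)_{i=0,1,2}\bigr|\,d\vartheta\,d\mathscr H^2,$$
where $\partial_1,\partial_2$ is an orthonormal tangent frame. We sum over the types, expand the determinant, and use the Cauchy--Schwarz inequality and \eqref{fisher}. The result is at most $C\mathscr H^2(\Sigma)$. So we can fix a generic $\eta$ for which $Z$ has at most $C\mass(Z)$ triple points, counted with multiplicity.

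For $P\in\cR$ let $a(P)$ be the fourth largest of the ratios $P_x/\eta_x$. On the open set where the largest ratio exceeds $a(P)$, send $P$ to the normalization of the vector $((P_x-a(P)\eta_x)^+)_x$. This is a continuous map to the $2$-skeleton, homotopic to the inclusion along segments. Its composition with $P$ sends $Z$ to a cycle in the $2$-skeleton. The coefficient of a triangle $\{x_0,x_1,x_2\}$ in this cycle is the degree at the point proportional to $(\eta_{x_0},\eta_{x_1},\eta_{x_2})$. The preimages of this point are the triple points of that type, and at each of them the local degree is $\pm1$.\qed

\section{Lower bounds on the filling mass}\label{s6}

Fix $p\geq2$. Let $\cN$ be a triangulation of the space obtained by attaching a disc to a circle by the $p$-fold covering map. We choose $\cN$ \emph{flag-no-square}: every set of pairwise adjacent vertices spans a simplex, and every circuit of four edges has a diagonal. Such triangulations exist for all polyhedra of dimension at most three \cite{PS}. The complex $\cN$ carries no nonzero integral $2$-cycle, and the sum $\nu$ of its triangles, oriented as the disc, has boundary divisible by $p$.

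Let $W$ be the right-angled Coxeter group generated by the vertices of $\cN$, two of them commuting when they are adjacent. Its Davis complex is a $3$-dimensional cube complex with vertex set $W$ and all vertex links equal to $\cN$. When the cubes are given the metric of small regular hyperbolic cubes, it is a CAT$(-1)$ space \cite[4.2.C]{G}, \cite[\S12.6]{D}.

Apply Theorem~\ref{tcox}, and let $K$ be the quotient of the Davis complex by the stabilizer of a point of $X$. By (a), $K$ is a finite, locally CAT$(-1)$ cube complex with vertex set $X$, links $\cN$, and injectivity radius at least $R^2/C$. Also by (a), there is $\sigma:X\to\{\pm1\}$ taking opposite values at the ends of each edge.

\begin{lemma}\label{ltors}
There are cellular integral chains $T_0$ and $\gamma$ in $K$, of dimensions $3$ and $2$, such that $\partial T_0=p\gamma$, all coefficients of $T_0$ are $\pm1$, and every cellular cycle homologous to $\gamma$ contains at least $\#X/4$ squares.
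\end{lemma}

\noindent{\sc Proof.} A cellular chain $B$ determines at each vertex $x$ a chain $B_x$ in the link $\cN$, and $(\partial B)_x=\pm\partial(B_x)$. A cube at $x$ is oriented by ordering its outgoing edges. Replacing $x$ by an adjacent vertex of the cube reverses this orientation and changes the sign of $\sigma$. So there is a chain $T_0$ with $(T_0)_x=\sigma(x)\nu$ for all $x$, and $\partial T_0=p\gamma$ for some cycle $\gamma$.

If $\gamma'=\gamma+\partial B$, then $p\gamma'_x=\pm\partial(\sigma(x)\nu+pB_x)$. The chain in parentheses is nonzero, hence it is not a cycle. Thus $\gamma'$ contains a square at every vertex.\qed

\medskip
Extend $f$ to $K$ by sending the centre of each cube to the average of the images of its vertices, and then affinely on the barycentric subdivision. By (b), the image of each cube has diameter at most a constant $C_0$. The polyhedral chains $T:=f_\sharp T_0$ and $\Gamma:=f_\sharp\gamma$ satisfy
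\begin{equation}\label{massT}
\partial T=p\Gamma,\qquad\mass(T)\leq C\,\#X.
\end{equation}

\begin{proposition}\label{pslice}
Every piecewise smooth integral $2$-cycle $Z$ homologous to $\Gamma$ in $U$ satisfies $\mass(Z)\geq\#X/C$. Consequently $\FV(\Gamma)\geq\sqrt R\,\#X/C$.
\end{proposition}

\noindent{\sc Proof.} The vertices of a simplex of $\cR$ lie in a ball of $K$ of radius $CR$, which is convex and isometric to a ball of the Davis complex. We define a continuous map $h:\cR\to K$, skeleton by skeleton, which sends each simplex into the closed convex hull of its vertices. Edges go to geodesics. For triangles we use Reshetnyak's majorization theorem \cite{Re}: a geodesic triangle in a CAT$(-1)$ space bounds a $1$-Lipschitz image of its hyperbolic comparison triangle. After projecting on the convex hull, we get a disc of area at most $\pi$. The extension to higher skeleta exists because convex hulls are contractible.

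Let $w$ belong to a cube of $K$ with vertex $x$. If $P_{x'}(f(w))>0$, then $|f(x')-f(x)|\leq20\rho+C_0<\sqrt R$, and so $d_X(x,x')<R$. Hence $h\circ P\circ f$ moves points by at most $CR$, and it is homotopic to the identity along geodesics. Since the polyhedral cycle $\Gamma$ represents $f_*[\gamma]$ in the $2$-dimensional polyhedron $f(K^{(2)})\subset U$, it follows that $h_\sharp P_\sharp Z$ is homologous to $\gamma$.

By Lemma~\ref{lcount}, the class of $\gamma$ therefore contains a Lipschitz cycle of area at most $C\mass(Z)$. In each $3$-cube we project this cycle radially to the boundary from a centre chosen by averaging, as in the proof of the deformation theorem. This multiplies the area by at most $C$, and produces a cellular cycle homologous to $\gamma$ with at most $C\mass(Z)$ squares. Lemma~\ref{ltors} gives the first statement.

Now let $Q$ be a polyhedral integral chain with $\partial Q=\Gamma$. Let $\phi$ be a smooth $1$-Lipschitz function that differs from ${\rm dist}(\cdot,f(X))$ by at most $1$. For almost every $r\in(C_0+1,\rho-1)$, the slice $\langle Q,\phi,r\rangle$ is a piecewise smooth cycle. Up to sign it is homologous to $\Gamma$ in $U$, through the part of $Q$ in $\{\phi\leq r\}$. Hence
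$$\mass(Q)\geq\int_{C_0+1}^{\rho-1}\mass(\langle Q,\phi,r\rangle)\,dr\geq(\rho-C_0-2)\,\#X/C,$$
and Lemma~\ref{lpoly} concludes the proof.\qed

\medskip\noindent{\bf Proof of Theorem~\ref{tmain} and Corollary~\ref{clift}.} Put $j=k-3$, and let $R$ be the largest power of two with $(\log R)^{m+3}\leq\log(N-j)$. We may regard $T$ and $\Gamma$ as chains in $\R^{N-j}$; by orthogonal projection, this does not change $\FV(\Gamma)$. Let $c=1/(m+4)$. By \eqref{massT} and Proposition~\ref{pslice}, for $N-k$ large,
$$\FV(\Gamma)\geq\frac{\sqrt R}C\,\mass(T)\geq2\exp\bigl((\log(N-k))^c\bigr)\mass(T).$$
This settles the case $k=3$.

If $j\geq1$, choose polyhedral chains $Q_0$ and $B$ with $\partial Q_0=\Gamma$ and $\partial B=pQ_0-T$. Let $I_\ell$ be the oriented cube $[0,\ell]^j$, and set
$$\Gamma':=\partial(Q_0\times I_\ell),\qquad T':=pQ_0\times I_\ell-\partial(B\times I_\ell)=T\times I_\ell-B\times\partial I_\ell.$$
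Then $\partial T'=p\Gamma'$ and $\mass(T')\leq\ell^j\mass(T)+2j\ell^{j-1}\mass(B)$. Almost every slice of a filling of $\Gamma'$ over a point of $(0,\ell)^j$ is a filling of a translate of $\pm\Gamma$, so $\FV(\Gamma')\geq\ell^j\FV(\Gamma)$. Taking $\ell$ large proves the theorem. The corollary follows from \eqref{lift}.\qed

\medskip\noindent{\bf Proof of Corollary~\ref{chilb}.} The group $W$ is infinite, so (a) gives $\#X\geq R^2/2$, while (b) gives ${\rm diam}f(K)\leq C\sqrt R$. If we rescale so that $\FV(\Gamma)=1$, then both the mass of $T$ and the diameter of its support tend to $0$ as $R\to\infty$. So we can find chains $T_i$ in $\R^{N_i}\subset\ell^2$, supported in the ball of radius $4^{-i}$ about the origin, with $\partial T_i=p\Gamma_i$, $\FV(\Gamma_i)=1$ and $\mass(T_i)\leq2^{-i}$.

Translate $T_i$ by $a_i=10\cdot2^{-i}e_1$. The closed balls $B_i$ of centre $a_i$ and radius $2\cdot4^{-i}$ are disjoint. Let $T$ be the sum of the translates, and let $E$ be the closed convex hull of their supports, which is compact. Then $\partial T$ is a flat limit of multiples of $p$, so that $\partial T=0$ $\modp$.

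Suppose that $Z\in{\bf I}_3(E)$ is a cycle with $Z=T$ $\modp$. Let $\pi_i(y)$ be the orthogonal projection of $y-a_i$ on $\R^{N_i}$, multiplied by $\min\{1,(2-4^i|y-a_i|)^+\}$. This map is $3$-Lipschitz, vanishes outside $B_i$, and sends $T$ to $T_i$. By \eqref{lift},
$$27\,\|Z\|(B_i)\geq\mass(\pi_{i\sharp}Z)\geq p-2^{-i}\geq1\qquad\text{for all }i,$$
which contradicts $\mass(Z)<\infty$.

Finally, suppose that $\partial T=p(A+\partial B)$ with $A\in\mathcal I_2(E)$ and $B\in\mathcal I_3(E)$. Then $A$ is a cycle, so it bounds a cone $A'\in\mathcal I_3(E)$, and $T-p(A'+B)$ is an integral cycle congruent to $T$. We have just seen that this is impossible.\qed

\section{Appendix}

We give here the proofs of two auxiliary statements.

\medskip\noindent{\bf Proof of Lemma~\ref{ltest}.} We use \cite[Theorem~1]{BKSSZ}: there is an absolute constant $\epsilon_1>0$ such that, if $\varphi:\F_2^M\to\F_2$ has relative distance $\delta$ from $\Pol_b$, then the sum of $\varphi$ over a uniformly random affine subspace of dimension $b+1$ is nonzero with probability at least $\min\{2^b\delta,\epsilon_1\}$.

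Let $M=\dim H$ and $b=M-d-1$. For $\xi\in\Pol_d(H)^*$, the functions $1_E$ with $\ev_E=\xi$ form a coset of $\Pol_b(H)$. Let $\|\xi\|$ be the least cardinality of such a set $E$. By the quoted theorem, $\xi(1_F)\neq0$ with probability at least $\min\{2^{-d-1}\|\xi\|,\epsilon_1\}$. Since $\epsilon_12^d\geq R$, the functional $\xi$ passes the test with probability at most
$$\exp\bigl(-\min\{\|\xi\|/(2R),1\}\bigr).$$
If $\#E<2^d$, interpolation gives $\|\ev_E\|=\#E$, and (ii) follows.

In the situation of (i), every $\xi$ in the span of the $\xi_a$ passes with probability $>1/2$, so that $\xi=\ev_{E(\xi)}$ with $\#E(\xi)\leq2R$. Since $6R<2^{d+1}$, interpolation shows that $E(\xi)$ is unique and that $\xi\mapsto1_{E(\xi)}$ is linear. Each point of the union of these sets therefore belongs to exactly half of them, and the union has at most $4R$ points.\qed

\begin{lemma}\label{lpoly}
If $\Gamma$ is a polyhedral integral cycle in $\R^N$, then $\FV(\Gamma)$ is the infimum of the masses of the polyhedral integral chains with boundary $\Gamma$.
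\end{lemma}

\noindent{\sc Proof.} Let $\partial Q=\Gamma$; by projecting on a ball we may assume that $Q$ has compact support. By \cite[4.2.21]{F} there are polyhedral integral chains $Q_i$, with supports in a fixed ball, which converge to $Q$ in flat norm and satisfy $\mass(Q_i)\to\mass(Q)$. The polyhedral cycles $\Gamma-\partial Q_i$ then bound integral currents $B_i$ with $\mass(B_i)\to0$. The deformation theorem \cite[4.2.9]{F}, applied with a sufficiently fine grid, replaces $B_i$ by a polyhedral chain $B_i'$ with the same boundary and $\mass(B_i')\leq C(N)\mass(B_i)+1/i$. The chains $Q_i+B_i'$ prove the lemma.\qed

\begin{thebibliography}{99}
\bibitem{AW} L.~Ambrosio, S.~Wenger, \emph{Rectifiability of flat chains in Banach spaces with coefficients in $\Z_p$}, Math. Z. 268 (2011).
\bibitem{AGS} G.~Arzhantseva, E.~Guentner, J.~\v Spakula, \emph{Coarse non-amenability and coarse embeddings}, Geom. Funct. Anal. 22 (2012).
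\bibitem{AOS} G.~Avramidi, B.~Okun, K.~Schreve, \emph{Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. 226 (2021).
\bibitem{Short} B.~Barak, P.~Gopalan, J.~H\aa stad, R.~Meka, P.~Raghavendra, D.~Steurer, \emph{Making the long code shorter}, SIAM J. Comput. 44 (2015).
\bibitem{BCG} G.~Besson, G.~Courtois, S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).
\bibitem{BKSSZ} A.~Bhattacharyya, S.~Kopparty, G.~Schoenebeck, M.~Sudan, D.~Zuckerman, \emph{Optimal testing of Reed--Muller codes}, FOCS 2010; arXiv:0910.0641.
\bibitem{CSV} Y.~Cornulier, Y.~Stalder, A.~Valette, \emph{Proper actions of wreath products and generalizations}, Trans. Amer. Math. Soc. 364 (2012).
\bibitem{D} M.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton Univ. Press, 2008.
\bibitem{F} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.
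\bibitem{GMRT} L.~Gennaioli, L.~Marinucci, F.~Rindler, H.~Turnbull, \emph{Normal and integral filling norms}, arXiv:2612.18885.
\bibitem{GVZ} P.~Gopalan, S.~Vadhan, Y.~Zhou, \emph{Locally testable codes and Cayley graphs}, ITCS 2014.
\bibitem{G} M.~Gromov, \emph{Hyperbolic groups}, in Essays in group theory, Springer, 1987.
\bibitem{JL} W.~Johnson, J.~Lindenstrauss, \emph{Extensions of Lipschitz mappings into a Hilbert space}, Contemp. Math. 26 (1984).
\bibitem{LM} X.~Li, F.~Manin, \emph{Homological filling functions with coefficients}, arXiv:2009.13489.
\bibitem{MS} A.~Marchese, S.~Stuvard, \emph{On the structure of flat chains modulo $p$}, Adv. Calc. Var. 11 (2018).
\bibitem{Mo} F.~Morgan, \emph{Area-minimizing currents bounded by higher multiples of curves}, Rend. Circ. Mat. Palermo 33 (1984).
\bibitem{O} M.~Otto, \emph{Highly acyclic groups, hypergraph covers, and the guarded fragment}, J. ACM 59 (2012).
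\bibitem{PS} P.~Przytycki, J.~\'Swi\k atkowski, \emph{Flag-no-square triangulations and Gromov boundaries in dimension $3$}, Groups Geom. Dyn. 3 (2009).
\bibitem{Re} Yu.~Reshetnyak, \emph{Inextensible mappings in a space of curvature no greater than $K$}, Siberian Math. J. 9 (1968).
\bibitem{Wh} B.~White, \emph{The least area bounded by multiples of a curve}, Proc. Amer. Math. Soc. 90 (1984).
\bibitem{LCY} L.~C.~Young, \emph{Some extremal questions for simplicial complexes V}, Rend. Circ. Mat. Palermo 12 (1963).
\bibitem{Y} R.~Young, \emph{Quantitative nonorientability of embedded cycles}, Duke Math. J. 167 (2018).
\end{thebibliography}
\end{document}
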